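\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\let\eps=\varepsilon
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\li}{\operatorname{li}}

\begin{document}
\title[Periodic orbits and maximal entropy for Sinai billiards]
{Periodic orbits and the measure of maximal entropy for Sinai billiard flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the flow of every planar Sinai billiard with finite horizon has a unique measure of maximal entropy, and that this measure mixes H\"older observables faster than any power of time. The number of closed orbits of length at most $t$ has an expansion to every order, with leading term $e^{ht}/ht$. For the collision map we obtain exponential rates in both problems.
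\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup.}
Let $Q$ be the complement in $\mathbb T^2$ of finitely many open convex scatterers with disjoint closures, whose boundaries are $C^3$ and have positive curvature. Let $\Phi_t$ be the billiard flow in $Q$ and $T$ its collision map. We assume that the horizon is finite, that is, every straight line enters a scatterer. Once incoming and outgoing vectors are identified, $\Phi_t$ is a continuous flow on a compact space. Denote by $h$ its topological entropy and by $\pi(t)$ the number of its primitive closed orbits of length at most $t$.

We prove that, for every $K$,
\begin{equation}\label{eq:goal1}
\pi(t)=\frac{e^{ht}}{ht}\left(\sum_{k=0}^{K-1}\frac{k!}{(ht)^k}+O(t^{-K})\right).
\end{equation}
We also prove that exactly one invariant probability measure $\mu$ has entropy $h$, and that
\begin{equation}\label{eq:goal2}
C_t(f,g):=\int f\cdot g\circ\Phi_t\,d\mu-\int f\,d\mu\int g\,d\mu=O(t^{-K})
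\end{equation}
for every $K$. The precise statements are Theorems \ref{thm:flow} and \ref{thm:map}. They have the following features:
\begin{itemize}
\item nothing is assumed about the frequency of almost tangential collisions, and in particular grazing periodic orbits are allowed;
\item $f$ and $g$ need only be H\"older on $Q\times S^1$, so they may jump at collisions and need not be smooth along the flow;
\item for the map $T$, the analogues of \eqref{eq:goal1} and \eqref{eq:goal2} hold with exponentially small errors.
\end{itemize}
We do not obtain exponential rates for the flow, and we do not know whether they hold for all tables.

\subsection{Related results}
For weakly mixing Axiom A flows, the relation $\pi(t)\sim e^{ht}/ht$ was proved by Parry and Pollicott \cite{PP83}, following Margulis. Polynomial error terms appear in \cite{PS01}. This theory covers open billiards without eclipse \cite{Mo91}, whose trapped orbits are never tangent to a scatterer. For smooth non-uniformly hyperbolic flows, lower bounds of order $e^{ht}/t$ are given in \cite{BCLLY}. For Sinai billiards, exponential upper and lower bounds on the number of periodic orbits go back to \cite{St89,BSC90,C91}. To our knowledge, even the leading term of \eqref{eq:goal1} was not known.

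The Liouville measure of a Sinai billiard is exponentially mixing for the map \cite{Y98} and for the flow \cite{BDL18}. The theory of the measure of maximal entropy is more recent. Baladi and Demers \cite{BD20} constructed this measure for the map and proved its uniqueness under a condition of sparse recurrence to the singularities. Climenhaga and Day \cite{CD} removed that condition. Demers and Korepanov \cite{DK24} obtained a polynomial rate of mixing under sparse recurrence, and a superpolynomial rate under a further complexity assumption. For the flow, Baladi, Carrand and Demers \cite{BCD24} proved existence, uniqueness and the Bernoulli property, again under sparse recurrence and without a rate. See \cite{DL26} for a survey of transfer operator methods for these billiards.

We follow the strategy by which Dolgopyat, N\'andori and P\`ene \cite{DNP} expanded the Liouville correlation functions of the Lorentz gas. Building on \cite{D98}, they control the twisted transfer operator of a Young tower at a frequency $\xi$ by comparing four inverse branches, whose temporal distance is the area of a quadrilateral. This yields a contraction of size $|\xi|^{-\alpha}$ for some $\alpha$.

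Two further ingredients are needed here. The first is a tower with exponential tails for the measure of maximal entropy. We obtain it by replacing the distance to the singularities, used in \cite{Y98}, with a combinatorial quantity. The point is that tangential collisions form a curve. On a curve the numbers of pasts and of futures add up instead of multiplying, so few cylinders touch the singularities (Lemma \ref{lem:thin}). The general principle that an entropy gap for the obstructions gives good symbolic dynamics is due to Hofbauer \cite{H79} and Buzzi \cite{Bu97}; see also \cite{CT16}. The use of homoclinic connections to prove uniqueness follows \cite{BCS22,LOP}. The second ingredient is to use many quadrilaterals at once. This makes $\alpha$ arbitrarily small, which is what allows sharp cutoffs and H\"older observables.

\subsection{Layout of the paper.}
Section \ref{sec:abs} treats suspensions over a full shift with countably many symbols. There Theorem \ref{thm:abs} deduces the analogues of \eqref{eq:goal1} and \eqref{eq:goal2} from the high frequency bound \eqref{eq:D}. In Section \ref{sec:bill} we construct the tower, check \eqref{eq:D}, and prove the theorem for the billiard flow. Section \ref{sec:map} deals with the collision map. The Appendix contains a Tauberian lemma.

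\section{Abstract results}\label{sec:abs}

\subsection{Notations}\label{sec:not}
Birkhoff sums of a function $\phi$ are denoted by $\phi_n$, and $\nu(\phi)=\int\phi\,d\nu$. The letters $C,c$ stand for positive constants which may change from line to line.

Consider a strongly connected directed graph with finitely many vertices and at most countably many edges, and the shift $\sigma$ on its bi-infinite edge paths. A function $\phi$ on paths is called H\"older if, for some $\theta<1$, its oscillation is $O(\theta^n)$ when the edges $x_{-n},\dots,x_n$ are fixed, $n\ge0$. We use the following result, see \cite[Chapter 2]{MU03} and \cite{S03}. (As usual, $\phi$ is cohomologous to a H\"older function of the future.)

\smallskip
\noindent{\bf (G)} {\it Let $\phi$ be H\"older and $\sum_e\sup_{x_0=e}(1+|\phi|)e^{\phi}<\infty$. Then the pressure $P(\phi)=\lim\frac1n\log\sum_{|w|=n}\sup_{[w]}e^{\phi_n}$ is finite, and $\phi$ has an invariant Gibbs measure, which is ergodic and charges every cylinder. Among invariant probability measures integrating $\phi$, it is the unique maximizer of $h_\nu+\nu(\phi)$, and the maximum is $P(\phi)$.}
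\smallskip

For the rest of this section the graph has one vertex and edge set $\cA$. Let $\Sigma=\cA^{\mathbb Z}$ and $\Sigma^+=\cA^{\mathbb N}$. On $\Sigma^+$ put $d(y,y')=\theta^n$, where $n$ is the length of the longest common prefix, and let $\|\psi\|=\|\psi\|_\infty+\Lip\psi$. Let $R:\Sigma^+\to\mathbb R$ and $h>\eps_0>0$ satisfy
\begin{equation}\label{eq:R}
\begin{gathered}
\inf R>0,\qquad |R(ay)-R(ay')|\le C\,d(y,y'),\\
P(-hR)=0,\qquad \sum_{a\in\cA}\sup_{[a]}e^{-(h-\eps_0)R}<\infty .
\end{gathered}
\end{equation}
Let $\nu$ be the Gibbs measure of $-hR$. Let $S_t$ be the suspension flow over $\Sigma$ with roof $R$, and $\mu$ the normalization of $\nu\times\mathrm{Leb}$.

There is a function $p>0$ such that $\log p+hR$ is the coboundary of a Lipschitz function and $\sum_ap(ay)=1$. Write $p^{(n)}=\prod_{k<n}p\circ\sigma^k$. Then $p^{(n)}(wy)$ is the conditional probability that the future $y$ is preceded by the word $w$. The twisted operators
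$$P_s\psi(y)=\sum_{a\in\cA}p(ay)e^{-sR(ay)}\psi(ay)$$
act on Lipschitz functions and are analytic in $s$ for $\Re s>-\eps_0$. The operator $P_0$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc \cite{MU03}. For $-\eps_0/2\le\Re s\le2$, bounded distortion gives
\begin{equation}\label{eq:LY}
\begin{gathered}
\|P_s^n\psi\|_\infty\le e^{n\gamma(s)}\|\psi\|_\infty,\qquad
\sum_{|w|=n}\|P_s^n1_{[w]}\|\le C_0(1+|s|)e^{n\gamma(s)},\\
\Lip(P_s^n\psi)\le C_0e^{n\gamma(s)}\big((1+|s|)\|\psi\|_\infty+\theta^n\Lip\psi\big).
\end{gathered}
\end{equation}
Here $\gamma(s)=\log\|P_{\Re s}1\|_\infty\le C|\Re s|$, and $\gamma(s)\le-c\,\Re s$ if $\Re s\ge0$.

\subsection{A general result under a high frequency assumption}

\begin{theorem}\label{thm:abs}
Assume \eqref{eq:R}. Suppose that there are integers $N=N(\xi)\asymp\log\xi$ such that, for every $\eps>0$ and all sufficiently large $\xi$,
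\begin{equation}\label{eq:D}
\|P_{i\xi}^N\psi\|_\infty\le1-\xi^{-\eps}\qquad\text{whenever }\|\psi\|_\infty\le1,\ \Lip\psi\le\xi^2 .
\end{equation}
Then the following statements hold for every $K$.

{\rm(a)} Let $f,g$ be measurable functions on the suspension with values in $[-1,1]$. Assume that $g(x,u)$ does not depend on $(x_k)_{k<0}$, that $\|f\circ S_\delta-f\|_{L^1(\mu)}\le\delta$ for all $\delta>0$, and that for all $n\ge0$
\begin{equation}\label{eq:f}
\int_0^{\min(R(x),R(x'))}|f(x,u)-f(x',u)|\,du\le R(x)\theta^n\quad\text{if $x_k=x'_k$ for all $k\le n$}.
\end{equation}
Then $|\mu(f\cdot g\circ S_t)-\mu(f)\mu(g)|\le C_Kt^{-K}$, with $C_K$ independent of $f$ and $g$.

{\rm(b)} The number of primitive closed orbits of $S$ of length at most $t$ is $\li(e^{ht})+O(e^{ht}t^{-K})$, where $\li y=\int_2^ydu/\log u$.
\end{theorem}

\begin{proof}
Call a function \emph{tame} if it is analytic near the strip $0\le\Re s\le1$ and its derivative of every order $k\ge0$ is $O_k((1+|s|)^4)$ on this strip. We will apply Lemma \ref{lem:taub}.

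{\bf Step 1: The resolvent.}
We claim that for each $\eps\in(0,1)$ there is $\xi_\eps$ such that
\begin{equation}\label{eq:res}
\sum_{n\ge0}\|P_s^n\|=O(|s|^2)\quad\text{on }U_\eps=\{|\Im s|\ge\xi_\eps,\ -|\Im s|^{-\eps}\le\Re s\le2\}.
\end{equation}
By complex conjugation we may assume $\xi=\Im s>0$. For $\Re s\ge\xi^{-\eps}$ the claim follows from \eqref{eq:LY}. Otherwise we use the norm
$$\|\psi\|_{(\xi)}=\max\big(\|\psi\|_\infty,\Lip\psi/(8C_0\xi)\big).$$
By \eqref{eq:LY} and \eqref{eq:D}, $\|P_{i\xi}^N\|_{(\xi)}\le1-\xi^{-\eps/2}$. By \eqref{eq:LY} again, $\|P_z^n\|_{(\xi)}\le C$ for $n\le N$ and $|z-i\xi|\le2/N$. Cauchy's estimate then gives $\|P_s^N-P_{i\xi}^N\|_{(\xi)}\le CN\xi^{-\eps}$. Hence $\|P_s^N\|_{(\xi)}\le1-\frac12\xi^{-\eps/2}$ and $\sum_n\|P_s^n\|_{(\xi)}\le CN\xi^{\eps/2}$. This proves \eqref{eq:res}.

For real $\xi\ne0$ the spectral radius of $P_{i\xi}$ is less than one. Indeed, $P_{i\xi}$ is quasi-compact by the usual Doeblin--Fortet argument. An eigenfunction $\psi$ with eigenvalue $z$, $|z|=1$, has constant modulus and satisfies $e^{-i\xi R}\psi=z\,\psi\circ\sigma$. Then $\psi^k$ is an eigenfunction of $P_{ik\xi}$ with eigenvalue $z^k$, which contradicts \eqref{eq:res} for large $k$.

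Near $s=0$, perturbation theory gives $P_s^n=\lambda_s^n\Pi_s+O(\vartheta^n)$ with $\vartheta<1$. Here $\Pi_s$ has rank one, $\lambda_0=1$ and $\lambda_0'=-\nu(R)\neq0$.

Finally, suppose that an analytic function is $O_\eps(|s|^3)$ on every $U_\eps$. Then all its derivatives are $O(|s|^4)$ for $0\le\Re s\le1$ and $|s|$ large. For the $k$-th derivative, apply Cauchy's estimate on discs of radius $\frac12|s|^{-1/(k+1)}$.

{\bf Step 2: Correlations.}
Let $\bar f(y,u)$ be the conditional expectation of $f(\cdot,u)$ given the future $y$. Put
$$f_s(y)=\sum_ap(ay)\int_0^{R(ay)}e^{-s(R(ay)-u)}\bar f(ay,u)\,du,\qquad g_s(y)=\int_0^{R(y)}e^{-su}g(y,u)\,du .$$
The conditional laws of the past given $y$ and given $y'$ have relative density $1+O(d(y,y'))$. So \eqref{eq:R} and \eqref{eq:f} imply $\|f_s\|\le C(1+|s|)$ and $\nu(|g_s|)\le C$ for $-\eps_0/2\le\Re s\le2$. Splitting according to the number of roof crossings, we see that $\nu(R)$ times the Laplace transform of $\mu(f\cdot g\circ S_t)$ equals
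$$\int\!\!\int_0^{R(x)}\!\!\int_u^{R(x)}e^{-s(v-u)}f(x,u)g(x,v)\,dv\,du\,d\nu(x)+\sum_{n\ge0}\nu\big(g_s\,P_s^nf_s\big).$$
By Step 1 the Laplace transform is $b/s$ plus a tame function, uniformly in $f$ and $g$. Ergodicity gives $b=\mu(f)\mu(g)$. The function $u(t)=2+\mu(f\cdot g\circ S_t)$ is $1$-Lipschitz and at least $1$, so $e^tu(t)$ is nondecreasing. Lemma \ref{lem:taub} proves (a).

{\bf Step 3: Periodic orbits.}
We use Ruelle's telescoping argument \cite{R90}. Let $w^\infty$ be the periodic repetition of a word $w$, and an arbitrary fixed point $y_0\in\Sigma^+$ if $w$ is empty. Let $w^-$ be $w$ without its last letter. For an operator $B$ put $\ell_0(B)=B1(y_0)$ and
$$\ell_m(B)=\sum_{|w|=m}\Big[(BP_s^m1_{[w]})(w^\infty)-(BP_s^m1_{[w]})\big((w^-)^\infty\big)\Big],\qquad m\ge1 .$$
By \eqref{eq:LY}, $|\ell_m(B)|\le C(1+|s|)\theta^{m/2}\|B\|$ for $-c\le\Re s\le2$. Moreover
$$\Xi_n(s):=\sum_{\sigma^ny=y}e^{-(h+s)R_n(y)}=\sum_{|w|=n}(P_s^n1_{[w]})(w^\infty)=\sum_{m=0}^n\ell_m(P_s^{n-m}).$$
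Thus $\Xi(s)=\sum_{n\ge1}\Xi_n(s)/n$ is analytic near each point $s\ne0$ of the strip, and is $O(|s|^3)$ on each $U_\eps$.

Near $0$ we obtain $\Xi_n(s)=b(s)\lambda_s^n+O(\vartheta_1^n)$, where $\vartheta_1<1$ and $b(s)=\sum_m\lambda_s^{-m}\ell_m(\Pi_s)$. For real $s$ we have $\Pi_s\psi=\nu_s(\psi)\psi_s$, where $\nu_s$ is a measure and $\nu_s(\psi_s)=1$. The series for $b(s)$ then telescopes to
$$\lim_{m\to\infty}\sum_{|w|=m}\nu_s([w])\psi_s(w^\infty)=1 .$$
So $b\equiv1$, and $\Xi(s)+\log(1-\lambda_s)$ is analytic at $0$. It follows that $\Xi'(s)+1/s$ is tame.

Let $\Psi(t)$ be the sum of the lengths $|\gamma|$ over all primitive closed orbits $\gamma$ and integers $k\ge1$ with $k|\gamma|\le t$. The Laplace transform of $e^{-ht}\Psi(t)$ is $-\Xi'(s)/(h+s)$. Lemma \ref{lem:taub} gives $\Psi(t)=e^{ht}(1/h+O(t^{-K}))$. The terms with $k\ge2$ contribute $O(te^{ht/2})$, and partial summation proves (b).
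\end{proof}

\section{Mixing and periodic orbits for the Sinai billiard flow}\label{sec:bill}

\subsection{Sinai billiards}
The collision space $M=\partial Q\times[-\frac\pi2,\frac\pi2]$ is a finite union of annuli, with coordinates $r$ (arclength) and $\varphi$ (angle with the normal). Tangential collisions count as collisions, so $T$ is a bijection of $M$. The flow is the suspension of $T$ under the free flight time $\tau$, which lies between two positive constants. Put
$$\cS_0=\{\varphi=\pm\pi/2\},\qquad \cS=T^{-1}\cS_0\cup\cS_0\cup T\cS_0 .$$
The finitely many components of $M\setminus\cS$ are called \emph{cells}. On each cell, $T$ and $T^{-1}$ are $C^2$ diffeomorphisms onto their images.

We write $x(k)$ for the cell containing $T^kx$, if there is one, and $x[k,l]=x(k)\cdots x(l)$. For a string $w$ of $n$ cells let $[w]=\{x:x[0,n-1]=w\}$. We call $w$ a \emph{word} if $[w]\ne\emptyset$. If $|w|=2m+1$, the centered cylinder is $\langle w\rangle=\{x:x[-m,m]=w\}$, and $m$ is its \emph{radius}. A point is \emph{regular} if its orbit avoids $\cS_0$.

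We need the following known facts.
\begin{enumerate}
\item[(B1)] There is a constant cone $\{C_1\le d\varphi/dr\le C_2\}$, $C_1>0$, which is preserved by $DT$. Its vectors are expanded by $DT^n$ by a factor of at least $c\theta_0^{-n}$, where $\theta_0<1$. Curves tangent to it are called unstable. The smooth pieces of the forward images of straight unstable segments have uniformly bounded curvature. The same holds for $T^{-1}$ and the reflected cone, which defines stable curves. See \cite[Chapter 4]{CM06}.
\item[(B2)] For $n\ge1$, the set $T^n\cS_0$ is a finite union of unstable curves and points, and $T^{-n}\cS_0$ is a finite union of stable curves and points. Every point of $T^{\pm1}\cS_0\setminus\cS_0$ lies on a continuous monotone curve in $T^{\pm1}\cS_0\cup\cS_0$ joining the two boundary circles of its annulus (continuation of singularities). See \cite[Chapter 4]{CM06}.
\item[(B3)] The centered cylinders of radius $m$ are the components of the complement of $\bigcup_{|k|\le m+1}T^k\cS_0$, and have diameter $O(\theta_0^m)$. Every point of $M$ lies in the closure of $O(m+1)$ of them (linear complexity). See \cite[Section 3]{BD20} and \cite{BSC90}.
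\item[(B4)] Let $W$ be a local unstable manifold and $W'$ a local stable manifold. For every large $n$ there is $z\in W$ such that $T^nz\in W'$ and $z,\dots,T^nz\notin\cS_0$. Indeed, all sufficiently high images of $W$ and preimages of $W'$ have smooth components crossing one and the same solid rectangle. See \cite[\S\S7.11--7.12]{CM06} and \cite[Section 5]{BD20}.
\item[(B5)] On each cell $d\tau=T^*\alpha-\alpha$, where $\alpha=\pm\sin\varphi\,dr$ and the sign depends only on the orientation convention. The invariant measure $\cos\varphi\,dr\,d\varphi$ has positive entropy. See \cite{CM06}.
\end{enumerate}

The main result of the paper is the following.

\begin{theorem}\label{thm:flow}
For every Sinai billiard with finite horizon:

{\rm(a)} The flow $\Phi_t$ has a unique measure of maximal entropy $\mu$.

{\rm(b)} For all $\eta\in(0,1]$ and $K$ there is $C$ such that
$$|C_t(f,g)|\le C\|f\|_{C^\eta}\|g\|_{C^\eta}\,t^{-K}$$
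for all $t\ge1$ and all $\eta$-H\"older functions $f,g$ on $Q\times S^1$.

{\rm(c)} For every $K$ we have $\pi(t)=\li(e^{ht})+O(e^{ht}t^{-K})$. This holds whether or not orbits with tangential collisions are counted.
\end{theorem}

Formula \eqref{eq:goal1} follows from (c) by expanding $\li$.

\subsection{Cylinders touching the singularities}\label{sec:thin}
In this subsection and the next, $\omega$ is either $\tau$ or the constant $1$. The second case is used in Section \ref{sec:map}.

Let $X$ be the compact subshift of all bi-infinite sequences of cells whose finite subblocks are words. By (B3), a regular point is determined by its sequence of cells, and we identify the two. On a cell we have $|\tau(x)-\tau(y)|\le d(x,y)+d(Tx,Ty)$. So $\omega$ defines a H\"older function on $X$.

We now let $h$ be the number for which $-h\omega$ has zero topological pressure on $X$. For $\omega=\tau$ we will see that this is the topological entropy of the flow. By (B5), $h>0$. Define the weight of a word by $q(w)=\sup_{[w]}e^{-h\omega_{|w|}}$, and that of a set of words by summation. Let $Z_n$ be the total weight of the words of length $n$, with $Z_0=1$. With $\beta=h\inf\omega>0$ we have
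\begin{equation}\label{eq:q}
q(uv)\le q(u)q(v),\qquad q(w)\le e^{-\beta|w|},\qquad Z_n=e^{o(n)} .
\end{equation}

\begin{lemma}\label{lem:interval}
If an unstable curve $W$ lies in a cell, then $W\cap[w]$ is connected or empty for every word $w$.
\end{lemma}

\begin{proof}
By induction it suffices to show that $TW\cap E$ is connected for each cell $E$ which meets $TW$. Both $TW$ and $E$ lie in the same component $D$ of $M\setminus(\cS_0\cup T\cS_0)$. The interior of every annulus meets $T\cS_0$, since the rays arriving at a scatterer in the plane do not all come from a single scatterer. By (B2), $D$ therefore lifts homeomorphically to the strip covering its annulus. We work in this lift.

The curve $TW$ can leave $E$ only at a point of $T^{-1}\cS_0$. By (B2) this point lies on a decreasing curve which separates the strip and misses $E$. The increasing curve $TW$ crosses it only once, so it does not return to $E$.
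\end{proof}

Call a word $w$ of length $2m+1$ \emph{singular} if the closure of $\langle w\rangle$ meets $\cS$. Let $\cB_m$ be the set of these words. For a periodic orbit $\gamma$ of $T$, let $\omega(\gamma)$ be the sum of $\omega$ over $\gamma$.

\begin{lemma}\label{lem:thin}
{\rm(a)} $q(\cB_m)\le Ce^{-\beta m/2}$.

{\rm(b)} The sum of $e^{-h\omega(\gamma)}$ over the periodic orbits $\gamma$ of least period $n$ which meet $\cS_0$ is at most $Ce^{-\beta n/4}$.
\end{lemma}

\begin{proof}
For $\zeta\in\cS_0$ let $l^\pm(\zeta)=\inf\{l\ge1:T^{\pm l}\zeta\in\cS_0\}$. By (B2), each of the sets $\{l^\pm=l\}$, $l<\infty$, is finite.

{\bf Step 1: Two estimates on $\cS_0$.}
The set $\{l^+\ge4\}$ is a finite union of open arcs, each of which is mapped by $T^2$ onto an unstable curve inside a cell. By Lemma \ref{lem:interval}, for every word $v$ the set
$$J_v=\{\zeta\in\cS_0:\zeta[2,|v|+1]=v\}$$
is a union of at most $C$ open arcs. By time reversal the same holds for $I_u=\{\zeta\in\cS_0:\zeta[-|u|-1,-2]=u\}$.

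Let $|v|=l-3$. The map $T^{l-2}$ sends each arc of $J_v$ to an unstable curve, which meets $T^{-2}\cS_0$ in boundedly many points. Hence
\begin{equation}\label{eq:bitangent}
\#\{\zeta\in J_v:l^+(\zeta)=|v|+3\}\le C .
\end{equation}

Now fix a length $k$. The arcs of the sets $I_u$, $|u|=k$, are pairwise disjoint, and so are the arcs of the sets $J_v$, $|v|=k$. Orient $\cS_0$. If an arc of one family meets an arc of the other, then one of the two contains an initial segment of the other one. Charge the pair to the latter arc. By disjointness each arc is charged at most once. Bounding the weight of the uncharged word by $e^{-\beta k}$, we get
\begin{equation}\label{eq:pairs}
\sum_{|u|=|v|=k,\ I_u\cap J_v\ne\emptyset}q(u)q(v)\le CZ_ke^{-\beta k}.
\end{equation}

{\bf Step 2: Proof of (a).}
Let $m\ge5$ and $w\in\cB_m$. Choose $y_n\in\langle w\rangle$ converging to a point $z\in\cS$. Write $z=T^i\zeta$ with $\zeta\in\cS_0$ and $|i|\le1$.

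Suppose $l^+(\zeta)\ge4$. The flow is continuous, and the trajectory of $y_n$ either hits or misses the scatterer near $\zeta$. So along a subsequence $T^ky_n\to T^2\zeta$ for some $k\in\{1,2,3\}$. Consequently, for $4\le l\le\min(l^+(\zeta),m)$, the word $\zeta[2,l-2]$ occurs in $w$, starting $k$ places to the right of the center. A symmetric statement holds for the past.

Consider first the words $w$ for which $l=l^+(\zeta)\le m$. Put $v=\zeta[2,l-2]$, or let $v$ be empty if $l\le3$. By \eqref{eq:q}, $q(w)\le q(v)e^{-\beta m}$. Given $v$, there are at most $C$ choices for $z$ by \eqref{eq:bitangent}, and then at most $Cm$ choices for $w$ by (B3). These words have total weight at most $Cm\,e^{-\beta m}\sum_{k\le m}Z_k$. The case $l^-(\zeta)\le m$ is symmetric.

In the remaining case $l^\pm(\zeta)>m$. The words $u=\zeta[2-m,-2]$ and $v=\zeta[2,m-2]$ occur disjointly in $w$ and determine it up to $C$ choices. Since $\zeta\in I_u\cap J_v$, \eqref{eq:pairs} bounds the total weight by $CZ_{m-3}e^{-\beta m}$. As $Z_k=e^{o(k)}$, (a) follows.

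{\bf Step 3: Proof of (b).}
We may assume that $n$ is large. If $\gamma$ has at least two points in $\cS_0$, one of them has $l^+\le n/2$. By \eqref{eq:bitangent} these orbits contribute at most $Ce^{-\beta n/2}\sum_{k\le n}Z_k$.

If $\gamma\cap\cS_0=\{\zeta\}$, define $u,v$ as at the end of Step 2, with $m=\lfloor n/2\rfloor$. They determine $\zeta[2,n-2]$ up to $C$ choices, and hence also $\zeta$ up to $C$ choices by \eqref{eq:bitangent}. Since $e^{-h\omega(\gamma)}\le q(u)q(v)$, we conclude by \eqref{eq:pairs}.
\end{proof}

Given $L_0$, let $\cD_n$ be the set of words of length $n$ in which singular subwords of radius at least $L_0$ cover at least $n/5$ positions.

\begin{lemma}\label{lem:D}
If $L_0$ is large enough, then $q(\cD_n)\le Ce^{-\beta n/160}$.
\end{lemma}

\begin{proof}
A finite family of intervals has a disjoint subfamily covering half of its union. So a word in $\cD_n$ is an alternating concatenation of arbitrary, possibly empty, words and of singular words of radius at least $L_0$, where the singular words have total length at least $n/10$. Put
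$$A=\sum_{k\ge0}e^{-\beta k/160}Z_k,\qquad B=\sum_{m\ge L_0}e^{\beta(2m+1)/8}q(\cB_m).$$
Since $e^{\beta n/160}=e^{-\beta n/160}e^{(\beta/8)(n/10)}$, \eqref{eq:q} gives
$$\sum_ne^{\beta n/160}q(\cD_n)\le\sum_{j\ge0}A^{j+1}B^j .$$
Here $A<\infty$, and $B\to0$ as $L_0\to\infty$ by Lemma \ref{lem:thin}(a).
\end{proof}

We fix such an $L_0$.

\subsection{Young towers}\label{sec:tower}
For $x\in X$ let
$$\rho_k(x)=\inf\{m\ge0:\ x[k-m,k+m]\text{ is not singular}\}.$$
For a regular point all $\rho_k$ are finite, by (B3). Conversely, suppose that all $\rho_k(x)$ are finite, and take $y_n\in\langle x[-n,n]\rangle$. By (B3), $y_n$ converges to some $y$. For each $k$, the points $T^ky_n$ eventually stay in a compact subset of $x(k)$. By induction on $|k|$, $T^ky_n\to T^ky\in x(k)$. So $x$ is a regular point.

Let $L\ge L_0$. We say that $t\in\mathbb Z$ is a \emph{cut} of $x$ if
\begin{equation}\label{eq:cut}
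\rho_k(x)\le L+|k-t|\qquad\text{for all }k\in\mathbb Z .
\end{equation}
Let $X_L$ be the set of sequences having infinitely many positive and infinitely many negative cuts. It consists of regular points. Three remarks follow at once from \eqref{eq:cut}.
\begin{enumerate}
\item[(C1)] If $t$ is a cut, then $k+\rho_k\le t+L$ for $k\le t$, and $k-\rho_k\ge t-L$ for $k\ge t$.
\item[(C2)] If $t'\ge t$ is a cut, then the inequalities \eqref{eq:cut} hold for all $k\ge t'$. If $t'\le t$ is a cut, they hold for all $k\le t'$.
\item[(C3)] If \eqref{eq:cut} fails for $k$, then the subword of radius $L+|k-t|$ centered at $k$ is singular and covers the position $t$.
\end{enumerate}

\begin{lemma}\label{lem:manifolds}
There is $\delta=\delta(L)>0$ with the following property. If $0$ is a cut of $x\in X_L$, then there is a stable curve $W^s(x)$, extending to length $\delta$ on both sides of $x$, whose points visit the same cells as $x$ at all times $k\ge-L$. Its forward images are stable curves with uniformly Lipschitz tangents. There is also an unstable curve $W^u(x)$ with the time-reversed properties.
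\end{lemma}

\begin{proof}
There are finitely many cylinders of radius at most $2L$. So there is $\delta_1>0$ such that $\rho_k(x)\le2L$ implies $d(T^kx,\cS)>2\delta_1$. This applies to every $k$ within distance $L$ of a cut. Choose $\delta$ much smaller than $\delta_1$, and so small that for $-L\le k\le0$ the map $T^k$ sends the $\delta$-ball around $x$ into the $\delta_1$-ball around $T^kx$. This choice depends only on $L$.

Let $t>0$ be a cut and $n=t+L$. Let $V(v)$, $0\le v\le\delta_1$, be a straight stable segment starting at $T^nx$, parametrized by arclength. Put $z(v)=T^{-n}V(v)$. Let $[0,v_*)$ be the maximal interval on which $z(v)[-L,n]=x[-L,n]$ and the length of $z([0,v])$ is less than $\delta$. We claim that $z([0,v_*))$ has length $\delta$.

For $0\le k\le n$ the curve $T^kz([0,v_*))$ is stable and has length at most $C\theta_0^k\delta<\delta_1$. In particular $v_*<\delta_1$. Let $z_k=\lim_{v\uparrow v_*}T^kz(v)$. For $-L\le k<0$ and for $t<k\le n$, we have $z_k\notin\cS$ by the choice of $\delta$. For $0\le k\le t$, (C1) gives $[k-\rho_k,k+\rho_k]\subset[-L,n]$. Then $z_k$ lies in the closure of a non-singular centered cylinder, and again $z_k\notin\cS$. So every $z_k$ lies in the open cell $x(k)$, and the condition on cells persists beyond $v_*$. This proves the claim.

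Doing the same in the opposite direction, we get a stable curve through $x$ of length $\delta$ on each side. Let $t\to\infty$ along cuts. By the curvature bound in (B1), a subsequence of these curves converges in $C^1$. For fixed $k\ge0$ their $k$-th images eventually stay in a compact subset of $x(k)$, by (C1). Hence the limit curve has the required properties. The curve $W^u(x)$ is obtained by reversing time.
\end{proof}

The stable and unstable cones are transversal. So by (B3) we can fix $L'\ge L$, as large as we wish, such that $W^u(x)$ and $W^s(y)$ intersect whenever $x,y\in X_L$ have a cut at $0$ and $x[-L',L']=y[-L',L']$.

Define a graph $G_L$ as follows. Its vertices are the words $x[t-L',t+L']$, where $x\in X_L$ and $t$ is a cut of $x$. Its edges are the words $e=x[t-L',t'+L']$, where $t<t'$ are consecutive cuts. Such an edge leads from the vertex at $t$ to the vertex at $t'$, and has \emph{duration} $n(e)=t'-t$. There are finitely many vertices.

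\begin{lemma}\label{lem:coding}
Reading off the edges is a bijection from the set of $x\in X_L$ with a cut at $0$ onto the set of bi-infinite paths in $G_L$. Moreover, $\sum_{n(e)=n}q(e)\le Ce^{-\beta n/160}$.
\end{lemma}

\begin{proof}
Injectivity is clear. Let $x,y\in X_L$ have a cut at $0$ with the same vertex, and let $z\in W^u(x)\cap W^s(y)$. Then $z$ agrees with $x$ on $(-\infty,L']$ and with $y$ on $[-L',\infty)$. By (C1), $\rho_k(z)=\rho_k(x)$ for $k\le0$ and $\rho_k(z)=\rho_k(y)$ for $k\ge0$. By (C2), the cuts of $z$ are the non-positive cuts of $x$ and the non-negative cuts of $y$. By induction, every finite path is realized in $X_L$.

A bi-infinite path therefore spells a sequence in $X$. By (C1) each $\rho_k$ is determined by the edge containing $k$. So the times of the vertices are cuts. By (C2) there are no other cuts. This proves surjectivity.

Let $t<t'$ be consecutive cuts. By (C1)--(C3), each position strictly between them is covered by a singular subword of $x[t-L,t'+L]$ of radius at least $L$. So an edge of large duration $n$ belongs to $\cD_{n+2L'+1}$, and Lemma \ref{lem:D} applies.
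\end{proof}

\begin{proposition}\label{prop:tower}
Every $T$-invariant probability measure $\nu$ satisfies $h_\nu(T)\le h\,\nu(\omega)$, and equality holds for exactly one measure $\nu_\omega$.

Moreover, $L$ and a vertex $o$ of $G_L$ can be chosen with the following properties. Let $\cA$ be the set of first return loops at $o$, and let $n(a)$ be the duration of $a\in\cA$. Let $\Lambda\subset M$ be the set identified with $\cA^{\mathbb Z}$ by Lemma \ref{lem:coding}, so that $\sigma$ is the first return map to $\Lambda$. Put $\hat\omega(x)=\omega_{n(x_0)}(x)$. Then, for some $\eps_0\in(0,h)$:
\begin{enumerate}
\item[(Y1)] $\sum_a\sup_{x_0=a}e^{-(h-\eps_0)\hat\omega}<\infty$, and $\gcd\{n(a):a\in\cA\}=1$;
\item[(Y2)] $P(-h\hat\omega)=0$, $\nu_\omega(\Lambda)>0$, and $\nu_\omega(\cdot\,|\Lambda)$ is the Gibbs measure of $-h\hat\omega$;
\item[(Y3)] $\sum_\gamma e^{-(h-\eps_0)\omega(\gamma)}<\infty$, where $\gamma$ runs over the periodic orbits of $T$ which miss $\Lambda$.
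\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: Equilibrium measures have cuts.}
Only countably many points of $\cS_0$ return to $\cS_0$. So an ergodic measure charging $\cS_0$ is periodic and has zero entropy. Every other ergodic measure can be viewed as a measure on $X$. The variational principle on $X$ gives $h_\nu\le h\nu(\omega)$. Call an invariant measure on $X$ an \emph{equilibrium} if equality holds. Since $X$ is a subshift on finitely many symbols, an ergodic equilibrium exists.

Let $\nu$ be ergodic on $X$, and suppose $\nu(X_L)=0$ for some $L\ge L_0$. Then almost surely $0$ is not a cut. For some $m$, with probability more than $1/2$, the inequality \eqref{eq:cut} with $t=0$ fails for some $|k|\le m$. By (C3) and the ergodic theorem, almost surely $x[0,n-1]\in\cD_n$ for all large $n$. The Shannon--McMillan--Breiman and Birkhoff theorems now give
$$q(\cD_n)\ge e^{n(h_\nu-h\nu(\omega))+o(n)}.$$
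By Lemma \ref{lem:D}, $\nu$ is not an equilibrium. So every equilibrium is carried by $X_L$ for each $L\ge L_0$. In particular it is a $T$-invariant measure on $M$.

{\bf Step 2: Subgraphs.}
On paths in $G_L$ put $\phi=-h\omega_{n(e)}$, where $e$ is the edge at position $0$. This function is H\"older by (B3). By Lemma \ref{lem:coding}, (G) applies to $\phi$, and to $\phi+\eps n(e)$ for small $|\eps|$, on every strongly connected subgraph $H$ containing a cycle. Let $P_H$ be the pressure of $\phi$ on $H$.

The duration is integrable for the Gibbs measure of $H$. So this measure is induced by an ergodic $T$-invariant probability measure $\nu_H$. By Abramov's formula, $P_H$ is a positive multiple of $h_{\nu_H}-h\nu_H(\omega)$. Hence $P_H\le0$, with equality if and only if $\nu_H$ is an equilibrium.

Conversely, let $\nu$ be an ergodic equilibrium. By Step 1 it induces an ergodic measure on the paths in one strongly connected component $H$ of $G_L$. For this measure $\phi$ is integrable, and the sum of the entropy and the integral of $\phi$ is zero. By (G), $\nu=\nu_H$. In particular, each component carries at most one ergodic equilibrium.

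{\bf Step 3: Uniqueness and aperiodicity.}
Let $\nu_{H_1},\dots,\nu_{H_d}$ be the ergodic equilibria, where the $H_i$ are components of $G_{L_0}$. Choose a periodic point $p_i$ coded by a closed path in $H_i$. By (B4), for some large $n$, all $i,j$ and $n'\in\{n,n+1\}$, there is a regular point $z\in W^u(p_i)$ with $T^{n'}z\in W^s(p_j)$. These finitely many orbits, and those of the $p_i$, stay at a positive distance from $\cS$. So by (B3) we can choose $L\ge L_0$ such that $\rho_k\le L$ along all of them. With this $L$, every time is a cut for these orbits.

Let $o_i$ be the vertex of $p_i$ in $G_L$ at time $0$. The connecting orbits show that all $o_i$ lie in one component $H$. A cut for $L_0$ is also a cut for $L$, and the Gibbs measure of $H_i$ charges all cylinders. Hence typical points of $\nu_{H_i}$ visit $o_i$. So all the $\nu_{H_i}$ are carried by $H$, and they coincide by Step 2. This defines $\nu_\omega$.

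Take $o=o_1$. Let $m$ be a large multiple of the period of $p_1$. The two orbits homoclinic to $p_1$ give closed paths at $o$ of durations $n+2m$ and $n+1+2m$. This proves the second part of (Y1).

{\bf Step 4: Paths avoiding $o$.}
Let $H'$ be a strongly connected component of $G_L\setminus\{o\}$ containing a cycle. Then $\nu_{H'}\ne\nu_\omega$, so $P_{H'}<0$. The pressure of $\phi+\eps n(e)$ on $H'$ is finite and convex for $\eps$ near $0$. Hence it is negative for some $\eps>0$. A path in $G_L\setminus\{o\}$ consists of boundedly many paths inside components, joined by single edges. So, for small $\eps_0$, the sum of $\sup e^{-(h-\eps_0)\omega_n}$ over all finite paths avoiding $o$ converges, where $n$ denotes the duration of the path.

This gives (Y1). Repeating Step 2 for the graph with one vertex and edge set $\cA$ gives (Y2). It also proves (Y3) for the periodic orbits which have a cut. Orbits meeting $\cS_0$ are covered by Lemma \ref{lem:thin}(b).

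It remains to consider a regular orbit of large least period $n$ without cuts. If some $\rho_k$ exceeds $n/8$, then the subword of radius $\lfloor n/8\rfloor$ centered at $k$ is singular. Otherwise, by (C3), the middle third of any subword of length $n$ is covered by singular words of radius at least $L$ lying inside this subword. In both cases some subword of length $n$ belongs to $\cD_n$. This subword determines the orbit, so Lemma \ref{lem:D} completes the proof of (Y3).
\end{proof}

\subsection{Condition \eqref{eq:D} for Sinai billiards}\label{sec:D}
Now take $\omega=\tau$ and $\theta=\theta_0^{1/2}$. Recall that $x_k\in\cA$ are the letters of $x\in\Lambda$, while $x(k)$ are its cells. By the proof of Lemma \ref{lem:coding}, two points of $\Lambda$ with the same future lie on each other's curves $W^s$, and similarly for the past and $W^u$. Integrating (B5) along these curves and telescoping, we obtain
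\begin{equation}\label{eq:action}
\begin{aligned}
\sum_{k\ge0}\big(\tau(T^kx)-\tau(T^ky)\big)&=\int_x^y\alpha\quad\text{for }y\in W^s(x),\\
\sum_{k<0}\big(\tau(T^kx)-\tau(T^ky)\big)&=\int_y^x\alpha\quad\text{for }y\in W^u(x).
\end{aligned}
\end{equation}

Fix a reference past, and let $x^*$ be the point with this past and with the future of $x$. Put
$$\chi(x)=\sum_{k\ge0}\big(\tau(T^kx)-\tau(T^kx^*)\big),\qquad R=\hat\tau-\chi+\chi\circ\sigma .$$
By Sinai's standard argument, $\chi$ and $R$ are H\"older with rate $\theta$, and $R$ depends only on the future. By \eqref{eq:action}, $|\chi|\le C\operatorname{diam}\Lambda$. Taking $L'$ large we get $\inf R>0$. So \eqref{eq:R} follows from (Y1) and (Y2).

Since $h>0$, the alphabet $\cA$ has at least two letters. Let $\cF\subset\cA$ be finite with $\#\cF\ge2$, and fix a cyclic permutation of $\cF$. If $x_i\in\cF$, let $x^i$ be obtained by applying this permutation to the letter $x_i$, and put $x^{ij}=(x^i)^j$. For $i<0\le j$ define the temporal distance
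$$D_{ij}(x)=\sum_{k\in\mathbb Z}\big[R(\sigma^kx)-R(\sigma^kx^i)-R(\sigma^kx^j)+R(\sigma^kx^{ij})\big].$$
Let $n=n(\xi)$ be the least integer with $\theta^n\le\xi^{-3}$. It does not depend on $\cF$.

\begin{lemma}\label{lem:area}
There is $c_\cF>0$ such that the following holds for all large $\xi$. If $x\in\Lambda$ and $x_{-n},\dots,x_{n-1}\in\cF$, then there are $-n\le i<0\le j<n$ with
$$c_\cF\le\xi\,|D_{ij}(x)|\le1 .$$
\end{lemma}

\begin{proof}
In this proof constants may depend on $\cF$.

{\bf Step 1: Distinct letters are separated.}
Let $y,z\in\Lambda$ with $y_0,z_0\in\cF$ and $m=n(y_0)\ge n(z_0)$. Suppose that $y$ and $z$ have the same cells on $[-L',m+L']$. By (C1), $\rho_k(y)=\rho_k(z)$ for $0\le k\le m$. By (C2), $n(z_0)$ is a cut of $y$, and its vertex is $o$. Hence $n(z_0)=m$ and $y_0=z_0$.

On the other hand, $\rho_k(y)\le L+L'+m$ for $-L'\le k\le m+L'$. So this piece of orbit stays at a definite distance from $\cS$, and all points in a ball of definite radius around $y$ have the same cells on this interval. Thus $y_0\ne z_0$ implies $d(y,z)\ge c$.

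{\bf Step 2: Choice of $i$ and $j$.}
Let $0\le j<n$ and $t_j=n(x_0)+\dots+n(x_{j-1})$. The points $\sigma^jx$ and $\sigma^jx^j$ are joined by an arc $V\subset W^u(\sigma^jx)$. By Step 1 its length lies between $c$ and $\delta$. For $0\le k\le t_j$ we have $\rho_k(x)\le L+\max_{a\in\cF}n(a)$. By Lemma \ref{lem:manifolds} and (C1), the curves $T^{-k}V$, $0\le k\le t_j$, therefore stay at a definite distance from $\cS$. Their tangents are uniformly Lipschitz and their lengths decrease geometrically. So $T^{-t_j}$ has bounded distortion on $V$, and
$$d_j:=d(x,x^j)\asymp\big\|DT^{t_j}(x)|_{E^u}\big\|^{-1}.$$
It follows that $d_0\ge c$, $d_{j+1}\ge c\,d_j$ and $d_{n-1}\le C\xi^{-3}$. Hence, for fixed $\kappa>0$ and large $\xi$, some $j$ satisfies
$$c\kappa\xi^{-1/2}\le d(x,x^j)\le\kappa\xi^{-1/2}.$$
By time reversal, the same bounds hold for $d(x,x^i)$ for some $-n\le i<0$.

{\bf Step 3: The area.}
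Join $x,x^i,x^{ij},x^j,x$, in this order, by arcs of the curves $W^s$ and $W^u$ alternately. Opposite sides are disjoint, because their points have different sequences of cells. Adjacent sides meet only at their common corner. So we get a simple closed curve bounding a quadrilateral $\Gamma$. The coboundary $\chi\circ\sigma-\chi$ does not contribute to $D_{ij}$. By \eqref{eq:action} and Stokes' theorem,
$$|D_{ij}(x)|=\Big|\oint_{\partial\Gamma}\alpha\Big|=\iint_\Gamma\cos\varphi\,dr\,d\varphi .$$
This is the identity used in \cite{DNP}; see also \cite[\S6.11]{CM06}.

By transversality of the cones, $\operatorname{diam}\Gamma\le C\kappa\xi^{-1/2}$. For the same reason, the two sides not containing $x$ stay at distance at least $c\kappa\xi^{-1/2}$ from $x$. The two sides containing $x$ lie in different cones, so $\Gamma$ contains a sector at $x$ with this radius and a definite opening. Also $\cos\varphi\ge c$ near $\Lambda$. Thus $|D_{ij}(x)|\asymp\kappa^2/\xi$, and it remains to choose $\kappa$ small.
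\end{proof}

\begin{lemma}\label{lem:high}
Condition \eqref{eq:D} holds with $N=2n(\xi)$.
\end{lemma}

\begin{proof}
Let $\eps_1>0$. Since $\sum_a\sup_{[a]}p<\infty$, we can choose $\cF$ such that $\sum_{a\in\cF}p(ay)\ge e^{-\eps_1}$ for all $y\in\Sigma^+$. Fix $y$, and let $\psi$ be as in \eqref{eq:D}. For $w=w_{-n}\cdots w_{n-1}\in\cA^N$ put
$$Y(w)=e^{-i\xi R_N(wy)}\psi(wy).$$
Write $P_{i\xi}^N\psi(y)=z\,|P_{i\xi}^N\psi(y)|$ with $|z|=1$. Since $|Y|\le1$,
\begin{equation}\label{eq:var}
\sum_wp^{(N)}(wy)\,|Y(w)-z|^2\le2\big(1-|P_{i\xi}^N\psi(y)|\big).
\end{equation}

Let $w\in\cF^N$. Choose $x\in\Lambda$ with $(x_k)_{k\ge-n}=wy$, and take indices $l<0\le j$ from Lemma \ref{lem:area}. In the series defining $D_{lj}(x)$, the terms with $k\ge n$ vanish and those with $k<-n$ add up to $O(\theta^n)$. So
$$R_N(wy)-R_N(w^ly)-R_N(w^jy)+R_N(w^{lj}y)=D_{lj}(x)+O(\xi^{-3}).$$
Changing the letter at position $j$ changes $\psi$ by at most $\xi^2\theta^n\le\xi^{-1}$. Therefore
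$$Y(w)Y(w^{lj})=e^{-i\xi D_{lj}(x)}\,Y(w^l)Y(w^j)+O(\xi^{-1}).$$
If all four values of $Y$ were within $c_\cF/10$ of $z$, this would give $|e^{-i\xi D_{lj}(x)}-1|\le0.4\,c_\cF+O(\xi^{-1})$. For large $\xi$ this contradicts Lemma \ref{lem:area}. So one of the four words, say $\tilde w$, satisfies $|Y(\tilde w)-z|\ge c_\cF/10$.

The words $w$ and $\tilde w$ differ in at most two letters, all of which lie in $\cF$. By bounded distortion, $p^{(N)}(\tilde wy)\ge c\,p^{(N)}(wy)$ with $c=c(\cF)$. Each $\tilde w$ arises from at most $N^2$ words $w$. Hence the left side of \eqref{eq:var} is at least
$$cN^{-2}\sum_{w\in\cF^N}p^{(N)}(wy)\ge cN^{-2}e^{-\eps_1N}.$$
Now $N\le C\log\xi$ with $C$ independent of $\eps_1$. Taking $\eps_1$ small in terms of $\eps$ proves \eqref{eq:D}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}
Invariant probability measures of $\Phi_t$ correspond bijectively to invariant probability measures $\nu$ of $T$, and have entropy $h_\nu(T)/\nu(\tau)$. So Proposition \ref{prop:tower} proves (a). By the variational principle, it also shows that the number $h$ of Section \ref{sec:thin} is the topological entropy of the flow.

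The map $(x,u)\mapsto\Phi_{u+\chi(x)}(x)$ conjugates the suspension $S_t$ with roof $R$ to the billiard flow on the union of the orbits through $\Lambda$. By (Y2) it carries the measure of Section \ref{sec:not} to $\mu$. By Lemma \ref{lem:high}, Theorem \ref{thm:abs} applies. Its part (b) counts the closed orbits meeting $\Lambda$, all of which are regular. By (Y3) there are $O(e^{(h-\eps_0)t})$ other closed orbits of length at most $t$. This proves (c).

To prove (b), first let $f,g$ be real Lipschitz functions on $Q\times S^1$ with norm at most $1$. We also view them as functions on the suspension. The probability of a collision in a time interval of length $\delta$ is $O(\delta)$. Hence $\|f\circ\Phi_\delta-f\|_{L^1(\mu)}\le C\delta$.

We use the following observation twice. Suppose that two trajectories pass through the same cells, and that their corresponding collision points in $M$ and collision times differ by at most $\delta$. Then they are $C\delta$-close in $Q\times S^1$, except during time intervals of length $\delta$ near the collisions.

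If $x_k=x'_k$ for all $k\le n$, the observation applies on $[0,R(x)]$ with $\delta=C\theta^n$. So a fixed multiple of $f$ satisfies the assumptions of Theorem \ref{thm:abs}(a).

By the definition of $\chi$, the observation also applies to $\Phi_{u+\chi(x)}(x)$ and $\Phi_u(x^*)$ for $u\ge t$, with $\delta=Ce^{-ct}$. Hence the function $g_t(x,u)=g(\Phi_{u+t}(x^*))$, which does not depend on the past, satisfies $\|g_t-g\circ\Phi_t\|_{L^1(\mu)}\le Ce^{-ct}$. Applying Theorem \ref{thm:abs}(a) to $f$ and $g_t$, we get $|C_{2t}(f,g)|\le C_Kt^{-K}$ for every $K$.

Finally, a function of $C^\eta$ norm $1$ is uniformly $C\delta^\eta$-close to a function of Lipschitz norm $C/\delta$. Take $\delta=t^{-K/\eta}$ and use the Lipschitz case with exponent $K+2K/\eta$. This proves (b). \qed

\section{The collision map}\label{sec:map}

Let $h_*$ be the exponential growth rate of the number of words of length $n$. By (B3), this is the topological entropy of $T$ in the sense of \cite{BD20}. Proposition \ref{prop:tower} with $\omega=1$ recovers the result of \cite{BD20,CD} that exactly one invariant measure $\nu_*$ has entropy $h_*$. It also gives the following rates.

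\begin{theorem}\label{thm:map}
For every Sinai billiard with finite horizon and every $\eta\in(0,1]$ there are $C,c>0$ such that
$$\big|\nu_*(f\cdot g\circ T^n)-\nu_*(f)\nu_*(g)\big|\le C\|f\|_{C^\eta}\|g\|_{C^\eta}\,e^{-cn}$$
for all $\eta$-H\"older functions $f,g$ on $M$. Moreover, for some $c>0$,
$$\#\{x\in M:T^nx=x\}=e^{h_*n}+O\big(e^{(h_*-c)n}\big).$$
\end{theorem}

\begin{proof}
Take $\omega=1$, so that $h=h_*$, and let $A(z)=\sum_az^{n(a)}$. By (Y1) and (Y2), $A$ converges in a disc of radius larger than $e^{-h_*}$, and $A(e^{-h_*})=1$. On $\Lambda$ the letters are independent, with law $e^{-h_*n(a)}$.

Thus $(T,\nu_*)$ is isomorphic to the stationary Markov chain on $\{(a,k):0\le k<n(a)\}$ which climbs the tower and then picks a new letter. Its return time to the base is aperiodic and has an exponential tail. By Kendall's renewal theorem \cite[Chapter 15]{MT}, the law of the chain at time $n$ converges to the stationary law exponentially fast in total variation, on average over a stationary starting point. Consequently, bounded functions of the states up to time $0$ and of the states from time $n$ on have exponentially small covariance. The state of the chain determines the cell. By (B3), $f$ and $g$ are uniformly $O(\theta_0^{\eta m})$-close to functions of $x[-m,m]$. Taking $m=\lfloor n/3\rfloor$ proves the first claim.

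The numbers of fixed points of $T^n$ whose orbits meet $\Lambda$ have the generating function $zA'(z)/(1-A(z))$. By aperiodicity, its only pole in a disc of radius slightly larger than $e^{-h_*}$ is the simple pole at $e^{-h_*}$, which contributes $e^{h_*n}$. By (Y3) there are $O(ne^{(h_*-\eps_0)n})$ other fixed points.
\end{proof}

\appendix
\section{A fact about Laplace transforms}

\begin{lemma}\label{lem:taub}
Let $u:[0,\infty)\to[0,\infty)$ be such that $e^{\kappa t}u(t)$ is nondecreasing for some $\kappa>0$. Assume that its Laplace transform converges for $\Re s>0$ and equals $b/s+H(s)$. Assume that $H$ is analytic near the strip $0\le\Re s\le1$, and that $|H^{(k)}(s)|\le C_k(1+|s|)^4$ on this strip for all $k\ge0$. Then $u(t)=b+O(t^{-K})$ for every $K$. The implied constant depends only on $K$, $\kappa$, the $C_k$ and a bound for $|b|$.
\end{lemma}

\begin{proof}
Let $\psi\ge0$ be smooth, supported in $[0,1]$, with integral one and Laplace transform $\hat\psi$. For $0<\delta\le1$ put $\psi_\delta(t)=\psi(t/\delta)/\delta$. Invert the Laplace transform of $(u-b)*\psi_\delta$ on a line $\Re s>0$, and move this line to the imaginary axis. For $t\ge1$ we get
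$$(u*\psi_\delta)(t)-b=\frac1{2\pi}\int_{\mathbb R}e^{i\xi t}H(i\xi)\hat\psi(i\delta\xi)\,d\xi .$$
Since $\xi\mapsto\hat\psi(i\xi)$ is a Schwartz function, $k$ integrations by parts show that the right side is $O(t^{-k}\delta^{-5})$. By monotonicity,
$$e^{-\kappa\delta}(u*\psi_\delta)(t)\le u(t)\le e^{\kappa\delta}(u*\psi_\delta)(t+\delta).$$
Take $\delta=t^{-K}$ and $k\ge6K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD24} Baladi, V., Carrand, J., Demers, M.~F., Measure of maximal entropy for finite horizon Sinai billiard flows, {\it Ann. H. Lebesgue} {\bf 7} (2024) 727--747.

\bibitem{BD20} Baladi, V., Demers, M.~F., On the measure of maximal entropy for finite horizon Sinai billiard maps, {\it J. Amer. Math. Soc.} {\bf 33} (2020) 381--449.

\bibitem{BDL18} Baladi, V., Demers, M.~F., Liverani, C., Exponential decay of correlations for finite horizon Sinai billiard flows, {\it Invent. Math.} {\bf 211} (2018) 39--177.

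\bibitem{BSC90} Bunimovich, L.~A., Sinai, Ya.~G., Chernov, N.~I., Markov partitions for two-dimensional hyperbolic billiards, {\it Russian Math. Surveys} {\bf 45} (1990) 105--152.

\bibitem{Bu97} Buzzi, J., Intrinsic ergodicity of affine maps in $[0,1]^d$, {\it Monatsh. Math.} {\bf 124} (1997) 97--118.

\bibitem{BCLLY} Buzzi, J., Crovisier, S., Lima, Y., Luo, C., Yang, D., Symbolic dynamics for non-uniformly hyperbolic flows, arXiv:2608.14095.

\bibitem{BCS22} Buzzi, J., Crovisier, S., Sarig, O., Measures of maximal entropy for surface diffeomorphisms, {\it Ann. of Math.} {\bf 195} (2022) 421--508.

\bibitem{C91} Chernov, N.~I., Topological entropy and periodic points of two-dimensional hyperbolic billiards, {\it Funct. Anal. Appl.} {\bf 25} (1991) 39--45.

\bibitem{CM06} Chernov, N., Markarian, R., {\it Chaotic billiards}, Math. Surveys Monogr. {\bf 127}, AMS, Providence, RI, 2006.

\bibitem{CD} Climenhaga, V., Day, J., Every finite horizon Sinai billiard map has a unique measure of maximal entropy, preprint.

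\bibitem{CT16} Climenhaga, V., Thompson, D.~J., Unique equilibrium states for flows and homeomorphisms with non-uniform structure, {\it Adv. Math.} {\bf 303} (2016) 745--799.

\bibitem{DK24} Demers, M.~F., Korepanov, A., Rates of mixing for the measure of maximal entropy of dispersing billiard maps, {\it Proc. Lond. Math. Soc.} {\bf 128} (2024).

\bibitem{DL26} Demers, M.~F., Liverani, C., Recent progress in the application of transfer operators to dispersing billiards, arXiv:2606.10155.

\bibitem{D98} Dolgopyat, D., Prevalence of rapid mixing in hyperbolic flows, {\it Ergodic Theory Dynam. Systems} {\bf 18} (1998) 1097--1114.

\bibitem{DNP} Dolgopyat, D., N\'andori, P., P\`ene, F., Asymptotic expansion of correlation functions for $\mathbb Z^d$ covers of hyperbolic flows, {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 58} (2022) 1244--1283.

\bibitem{H79} Hofbauer, F., On intrinsic ergodicity of piecewise monotonic transformations with positive entropy, {\it Israel J. Math.} {\bf 34} (1979) 213--237.

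\bibitem{LOP} Lima, Y., Obata, D., Poletti, M., Measures of maximal entropy for non-uniformly hyperbolic maps, preprint, 2024.

\bibitem{MU03} Mauldin, R.~D., Urba\'nski, M., {\it Graph directed Markov systems}, Cambridge Tracts in Math. {\bf 148}, Cambridge Univ. Press, 2003.

\bibitem{MT} Meyn, S., Tweedie, R.~L., {\it Markov chains and stochastic stability}, 2nd ed., Cambridge Univ. Press, 2009.

\bibitem{Mo91} Morita, T., The symbolic representation of billiards without boundary condition, {\it Trans. Amer. Math. Soc.} {\bf 325} (1991) 819--828.

\bibitem{PP83} Parry, W., Pollicott, M., An analogue of the prime number theorem for closed orbits of Axiom A flows, {\it Ann. of Math.} {\bf 118} (1983) 573--591.

\bibitem{PS01} Pollicott, M., Sharp, R., Error terms for closed orbits of hyperbolic flows, {\it Ergodic Theory Dynam. Systems} {\bf 21} (2001) 545--562.

\bibitem{R90} Ruelle, D., An extension of the theory of Fredholm determinants, {\it Publ. Math. IH\'ES} {\bf 72} (1990) 175--193.

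\bibitem{S03} Sarig, O., Existence of Gibbs measures for countable Markov shifts, {\it Proc. Amer. Math. Soc.} {\bf 131} (2003) 1751--1758.

\bibitem{St89} Stojanov, L., An estimate from above of the number of periodic orbits for semi-dispersed billiards, {\it Comm. Math. Phys.} {\bf 124} (1989) 217--227.

\bibitem{Y98} Young, L.-S., Statistical properties of dynamical systems with some hyperbolicity, {\it Ann. of Math.} {\bf 147} (1998) 585--650.

\end{thebibliography}
\end{document}
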